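\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\hW}{\widehat W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{A Simon--Lieb inequality for the $\HH^{2|2}$ model and absence of
an upper critical dimension for reinforced random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

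\begin{document}
\maketitle

\begin{abstract}
We prove that the critical behaviour of the vertex-reinforced jump process
and of the edge-reinforced random walk on $\Z^d$ differs from that on the
Bethe lattice in every dimension $d\geq3$. At the critical point the range
of an excursion has finite mean on a tree, whereas on $\Z^d$ its truncated
mean diverges polynomially. For the edge-reinforced walk with initial weights
of order $|x|^{-d-\alpha}$ and $\alpha$ small, we show that the corresponding
exponent is of order $\alpha/d$, and that the escape probability vanishes
with an exponent at least of order $d/\alpha$. Thus the exponents do not
become constant in high effective dimension. The main tool is a Simon--Lieb
inequality for the $\HH^{2|2}$ sigma model, valid on every weighted graph.
\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

The vertex-reinforced jump process (VRJP) and the linearly edge-reinforced
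random walk (ERRW) are mixtures of reversible walks, with mixing measures
given by Zirnbauer's $\HH^{2|2}$ model of the Anderson transition
\cite{Z,ST}. On $\Z^2$ the VRJP is recurrent, as was first shown, in the
sense of infinite expected local time, by Bauerschmidt, Helmuth and Swan
\cite{BHS}. Wang and Zeng \cite{WZ} have recently proved that its environment
is exponentially localised. For $d\geq3$ both walks are recurrent for small
initial weight $\beta$ and transient for large $\beta$
\cite{DS,DSZ,ST,ACK,DST}, with a single threshold $\beta_c$ \cite{Pou}.
See \cite{BH} for a survey. This paper concerns the behaviour at and near
$\beta_c$.

For percolation and the Ising model, critical behaviour in high dimensions
agrees with that on a regular tree, or Bethe lattice. Whether this is so for
the Anderson transition is an old question. Efetov argued that the solution
on the tree describes lattices of high dimension \cite{Ef}. Mirlin and
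Fyodorov argued that it describes no finite dimension, and that the exponent
of the order parameter grows linearly with $d$, so that the upper critical
dimension is infinite \cite{MF}. Numerical and perturbative evidence favours
the second view \cite{EM,TBT,BGRT}.

Our first result rules out the behaviour of the tree in every dimension.
Let $R$ be the number of distinct vertices visited by the walk before it
first returns to its starting point. On a regular tree, $\E R$ is finite at
the critical point (Proposition~\ref{prop:tree}).

\begin{theorem}\label{thm:nn}
Consider the nearest-neighbour VRJP or ERRW on $\Z^d$, $d\geq3$. There is
$c>0$ such that for $\beta_c/2\leq\beta\leq\beta_c$ and $n\geq2$,
\begin{equation}
 \E_\beta[R\wedge n]\geq \frac{c}{(\log n)^5}\,
 \min\Bigl\{n^{1/d},\frac1{\beta_c-\beta}\Bigr\}.
\end{equation}
In particular, $\E_\beta R\geq(\beta_c-\beta)^{-1+o(1)}$ as
$\beta\uparrow\beta_c$, and $\E_{\beta_c}R^p=\infty$ for all $p>1-1/d$.
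\end{theorem}

This leaves open the possibility that the exponents settle, in high
dimensions, on values other than those of the tree. We do not exclude this
for nearest-neighbour walks. We do exclude it for the long-range ERRW, for
which the role of the dimension is played by $2d/\alpha$.
Theorem~\ref{thm:lr} shows that the growth exponent of
$\E_{\beta_c}[R\wedge n]$ lies between two multiples of $\alpha/d$, and that
the order of the transition grows at least linearly in $d/\alpha$.

Both results rest on a correlation inequality for the $\HH^{2|2}$ model,
Theorem~\ref{thm:SL}. Its proof uses a path expansion modelled on Aizenman's
backbone representation of the Ising model \cite{A}. The paths come from the
spanning tree that accompanies the $\HH^{2|2}$ field in \cite{MRT}.

\subsection{Model definitions}

\subsubsection{Reinforced walks}

Let $V$ be a vertex set with symmetric weights $W_{xy}\geq0$, $x\neq y$. The
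VRJP jumps from $x$ to $y$ at rate $W_{xy}(1+L^y)$, where $L^y$ is the time
spent at $y$ so far. The ERRW with initial weights $a_e$ leaves a vertex
along an incident edge $e$ with probability proportional to $a_e+N_e$, where
$N_e$ counts the earlier crossings of $e$. It is the jump chain of the VRJP
with independent weights $W_e\sim\mathrm{Gamma}(a_e,1)$
\cite[Theorem~1]{ST}, and we regard it as such.

On $\Z^d$ we fix a symmetric summable kernel $J$, and take
$W_{xy}=\beta J(x-y)$ for the VRJP and $a_{xy}=\beta J(x-y)$ for the ERRW.
We write $|x|$ for the supremum norm and $\Lambda_r=\{|x|\leq r\}$. The
\emph{nearest-neighbour} kernel is the indicator function of the $2d$ unit
coordinate vectors. A \emph{long-range} kernel with exponent
$\alpha\in(0,1)$ satisfies $\sum_xJ(x)=1$, $J(0)=0$ and
$J(x)\asymp|x|^{-d-\alpha}$ for $x\neq0$. The walks start at $0$, and
\[
 \theta(\beta)=\P_\beta(R=\infty),\qquad
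 \beta_c=\inf\{\beta:\theta(\beta)>0\}.
\]
Thus $\theta$ is the probability of never returning to $0$. If an event is
decided by the time the walk has visited $n$ vertices, its probability is the
limit of its probabilities on large boxes or tori. We use this to transfer
statements from finite graphs to $\Z^d$. Constants $c,C$ may depend on $d$
and $J$.

\subsubsection{The $\HH^{2|2}$ model}

We only need the horospherical marginal of the model. For $V$ finite and
connected and $a\in V$, this is the probability measure $\avg{\cdot}_a$ on
$\{t\in\R^V:t_a=0\}$ given by
\begin{equation}\label{e:t}
 e^{-\sum_{\{x,y\}}W_{xy}(\cosh(t_x-t_y)-1)}\sqrt{D_W(t)}
 \prod_{x\neq a}\frac{e^{-t_x}dt_x}{\sqrt{2\pi}},\qquad
 D_W(t)=\sum_T\prod_{xy\in T}W_{xy}e^{t_x+t_y},
\end{equation}
where $T$ runs over spanning trees. The \emph{two-point function} is
$\tau_W(a,b)=\avg{e^{t_b/2}}_a$. On a disconnected graph we restrict to the
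component of $a$, and $\tau_W(a,b)=0$ for $b$ outside it. For a single edge
of weight $w$ the two-point function equals
\[
 \kappa(w)=\int_\R p_w(t)\,dt,\qquad
 p_w(t)=\sqrt{w/2\pi}\,e^{-w(\cosh t-1)}.
\]
For random weights, $\tau_S(a,b)$ denotes the expected two-point function of
the subgraph induced by $S$, and is zero if $b\notin S$.

\subsection{Results}

\subsubsection{Hyperbolic Simon--Lieb inequality}

\begin{theorem}\label{thm:SL}
Let $V$ be finite, let the weights $W_e,\Delta_e\geq0$ all be independent,
and let $W'=W+\Delta$. Write $\tau=\E\tau_W$ and $\tau'=\E\tau_{W'}$. Then,
with $0/0=0$,
\begin{equation}\label{e:SL}
 \tau(a,b)\leq\tau'(a,b)\leq\tau(a,b)+\sum_{y\neq z}\tau(a,y)\,
 \E\Bigl[\frac{\Delta_{yz}}{W'_{yz}}\kappa(W'_{yz})\Bigr]\,\tau'(z,b).
\end{equation}
In particular, for independent weights and $a\in S\subset V$,
\begin{equation}\label{e:SL2}
 \tau_V(a,b)\leq\tau_S(a,b)+\sum_{y\in S,\,z\notin S}
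 \tau_S(a,y)\,\E\kappa(W_{yz})\,\tau_V(z,b).
\end{equation}
\end{theorem}

\begin{remark}
The first inequality in \eqref{e:SL} is due to Poudevigne \cite{Pou}.
Inequality \eqref{e:SL2} is the analogue of the Ising inequality of Simon and
Lieb \cite{Si,Li}. Related finite-size criteria are known for the Anderson
model \cite{ASFH}, and one is used in \cite{WZ} to pass from superpolynomial
to exponential decay. Here it is essential that \eqref{e:SL2} loses no power
of $|S|$. It is an equality if $b\notin S$ and a single edge leaves $S$.
\end{remark}

On $\Z^d$, let $\chi_r=\sum_y\tau_{\Lambda_r}(0,y)$ and
$\chi=\lim_r\chi_r$. The following consequences are derived as for
percolation \cite{AN,DT,BB}.

\begin{corollary}\label{cor:chi}
Consider the long-range ERRW, or a nearest-neighbour walk, in which case set
$\alpha=1$. Then $\beta_c>0$. If $\beta_c<\infty$, then for
$\beta_c/2\leq\beta\leq\beta_c$ and $r\geq1$,
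\begin{equation}
 \chi_r\geq c\min\{r^\alpha,(\beta_c-\beta)^{-1}\}.
\end{equation}
\end{corollary}

\begin{proof}
Let $\varphi_k=\sum_{y\in\Lambda_k,z\notin\Lambda_k}
\tau_{\Lambda_k}(0,y)\E\kappa(W_{yz})$. Apply \eqref{e:SL2} with
$S=(a+\Lambda_k)\cap V$, sum over $b$ and maximise over $a$. For $V$ any box
or sufficiently large torus, this gives
\begin{equation}\label{e:phi}
 \varphi_k\leq\tfrac12\quad\Longrightarrow\quad
 \max_a\sum_b\tau_V(a,b)\leq2\chi_k .
\end{equation}
By \eqref{e:two} and \eqref{e:kappa} below, the expected number of vertices
visited before $L^0$ reaches $\ell$ is at most $C(1+\ell)\chi$. So
$\chi<\infty$ implies $\theta=0$. Since $\varphi_0\to0$ as $\beta\to0$, we
have $\beta_c>0$.

When $\beta\geq\beta_c/2$ is increased to $\beta+\varepsilon$, the
expectation in \eqref{e:SL} is at most $C\varepsilon J(z-y)$. For the VRJP
this holds as $\kappa\leq1$. For the ERRW it is at most
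$\E\kappa(\Delta_{yz})$ by concavity, and \eqref{e:gamma} applies. Summing as
before, $\chi(\beta+\varepsilon)<\infty$ whenever
$C\varepsilon\chi(\beta)<1$. Hence $\chi\geq c/(\beta_c-\beta)$, and
$\chi=\infty$ at $\beta_c$.

Finally,
\begin{equation}\label{e:avg}
 \sum_{k=1}^r\varphi_k\leq C\chi_r\max_y\sum_{k=|y|}^r\sum_{|z|>k}J(z-y)
 \leq Cr^{1-\alpha}\chi_r .
\end{equation}
So either $\chi_r\geq cr^\alpha$, or $\varphi_k\leq\frac12$ for some
$k\leq r$, and then $\chi_r\geq\chi/2$.
\end{proof}

\subsubsection{Consequences for the range}

The sum $\chi_r$ could a priori be dominated by vertices that the walk is
very unlikely to visit. Up to logarithms this does not happen.

\begin{theorem}\label{thm:range}
For the VRJP or ERRW on $\Z^d$ with any summable kernel, and $r\geq2$,
\begin{equation}
 \chi_r\leq C(\log r)^5\,\E\bigl[R\wedge|\Lambda_{4r}|\bigr],
\end{equation}
where $C$ depends only on $d$ and on an upper bound for $\beta\sum_xJ(x)$.
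\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:nn}]
As $R\geq1$ we may assume that $n$ is large. Combine
Corollary~\ref{cor:chi} and Theorem~\ref{thm:range}, with $r$ the largest
integer such that $|\Lambda_{4r}|\leq n$.
\end{proof}

The logarithm in Theorem~\ref{thm:range} is that of the volume of a ball,
and this is where $\Z^d$ differs from a tree. The next statement is proved in
Appendix~\ref{app:tree} by a standard branching random walk estimate.

\begin{proposition}\label{prop:tree}
For the VRJP and the ERRW with constant initial weight on the rooted $b$-ary
tree, $b\geq2$, one has $\E_{\beta_c}R<\infty$.
\end{proposition}

\subsubsection{Dependence of the exponents on the dimension}

\begin{theorem}\label{thm:lr}
There is an absolute constant $C_*$ with the following property. Consider the
long-range ERRW on $\Z^d$, with $d\geq1$ and $0<\alpha\leq1/C_*$. Then
$0<\beta_c<\infty$, and for $n\geq2$ and $\beta\geq\beta_c$,
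\begin{gather}
 \frac{c\,n^{\alpha/d}}{(\log n)^5}\leq\E_{\beta_c}[R\wedge n]
 \leq Cn^{C_*\alpha/d},\label{e:lr1}\\
 \theta(\beta)\leq C(\beta-\beta_c)^{d/(C_*\alpha)}.\label{e:lr2}
\end{gather}
In particular, $\theta(\beta_c)=0$.
\end{theorem}

\begin{remark}
Long-range percolation also has a continuous transition for $\alpha<d$
\cite{Be,Hu}, but there the order parameter grows at least linearly, whatever
the value of $\alpha$ \cite{AB}. The difference is that the field $t$
performs a random walk along a path of long edges. The same mechanism gives
the transition of infinite order found on trees by Poudevigne and Wildemann
\cite{PW}.
\end{remark}

\begin{remark}
We have not optimised $C_*$, and our value is large. Scaling heuristics
suggest that the exponents in \eqref{e:lr1} and \eqref{e:lr2} are
$2\alpha/(d+\alpha)$ and $(d-\alpha)/(2\alpha)$. We prove neither these
values nor a power-law lower bound on $\theta$.
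\end{remark}

\section{Effective weights and boundary spins}

In this section $V$ is finite and $W$ is deterministic. We recall the
representations that we need, and then prove two inequalities for the model
with prescribed boundary spins.

\subsection{The mixing measure}

Let $\cC(a,B)$ be the effective conductance between $a$ and $B$ for the
conductances $C_{xy}=W_{xy}e^{t_x+t_y}$. By \cite[Theorem~2]{ST}, the VRJP
started at $a$ and run in the time scale $\sum_x((1+L^x)^2-1)$ is the
mixture, under $\avg{\cdot}_a$, of the Markov processes with rates
$\frac12W_{xy}e^{t_y-t_x}$. Hence
\begin{equation}\label{e:hit}
 \P(\text{the walk visits $B$ before $L^a=\ell$})
 =1-\avg{e^{-(\ell+\ell^2/2)\cC(a,B)}}_a .
\end{equation}
From \eqref{e:t}, the increments of $t$ on different sides of a cut vertex
are independent, and
\begin{equation}\label{e:root}
 \avg{e^{t_b}F}_a=\avg{F}_b
\end{equation}
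for functions $F$ of the increments of $t$.

\subsection{Effective weights}

Let $U$ be a finite set with weights $W$, and let $\eta\in[0,\infty)^U$.
Consider positive definite matrices $H$ with off-diagonal entries $-W_{xy}$.
The inverse $G=H^{-1}$ has non-negative entries. By \cite[Theorem~3]{STZ} and
\cite[Lemmas~4 and~5]{SZ},
\begin{equation}\label{e:nu}
 \nu^{W,\eta}(dH)=1_{H>0}\,
 \frac{e^{-\frac12(1,H1)-\frac12(\eta,G\eta)+(\eta,1)}}{\sqrt{\det H}}
 \prod_{x\in U}\frac{dH_{xx}}{\sqrt{2\pi}}
\end{equation}
is a probability measure with the following properties.
\begin{itemize}
\item[(a)] For $U'\subset U$, the block $H_{U'}$ has law $\nu^{W,\eta'}$,
where $\eta'_x=\eta_x+\sum_{y\in U\setminus U'}W_{xy}$. Given $H_{U'}$, the
Schur complement on $U\setminus U'$ has the law \eqref{e:nu} with parameters
$W+WH_{U'}^{-1}W$ and $\eta+WH_{U'}^{-1}\eta$.
\item[(b)] If $U=V\setminus\{a\}$ and $\eta_x=W_{xa}$, then $G\eta$ has the
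law of $(e^{t_x})_{x\in U}$ under $\avg{\cdot}_a$.
\end{itemize}

Now fix a set $A\subset V$ of \emph{terminals} and let $U=V\setminus A$. Let
$H$ have law $\nu^{W,W1_A}$ on $U$, and define the \emph{effective weights}
\[
 \hW_{ij}=W_{ij}+\sum_{x,y\in U}W_{ix}G_{xy}W_{yj},\qquad i\neq j\in A .
\]
For $a\in A$, properties (a) and (b) couple $H$ with $t$ in such a way that,
given $H$, the field $t_A$ has the law \eqref{e:t} with weights $\hW$. In
this coupling the Laplacian of the network $C$, restricted to $U$, is
$e^tHe^t$, and the network reduced to $A$ has conductances
$\hW_{ij}e^{t_i+t_j}$.

For $A=\{a,b\}$, which is understood whenever no terminals are specified, we
get $\cC(a,b)=\hW_{ab}e^{t_a+t_b}$. Given $\hW_{ab}=w$, the variable $t_b$
has density $e^{-t/2}p_w(t)$, and $2w(\cosh t_b-1)$ has the law of $\xi^2$
with $\xi$ standard Gaussian. Therefore
\begin{equation}\label{e:two}
 \tau_W(a,b)=\E\kappa(\hW_{ab}),\qquad
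 \P(\text{the walk visits $b$ before $L^a=\ell$})=1-\E e^{-\ell\hW_{ab}} .
\end{equation}
Moreover $\kappa(w)=\E\sqrt{4w/(4w+\xi^2)}$ is a Bernstein function
increasing from $0$ to $1$. So there is a probability measure $\pi$ on
$(0,\infty)$ with
\begin{equation}\label{e:kappa}
 \kappa(w)=\int(1-e^{-\ell w})\,\pi(d\ell),\qquad
 c\sqrt{w\wedge1}\leq\kappa(w)\leq C\sqrt w\,\log(2+1/w).
\end{equation}
In particular $\pi([\ell,\infty))\leq C\ell^{-1/2}\log(2+\ell)$, and for a
$\mathrm{Gamma}(s,1)$ variable $\Gamma$,
\begin{equation}\label{e:gamma}
 \E\kappa(\Gamma)\leq s\int\log(1+\ell)\,\pi(d\ell)=Cs .
\end{equation}

\subsection{Boundary spins}

View $\HH^2$ as the upper sheet of $\{u\cdot u=-1\}$ in Minkowski space
$\R^{2,1}$. In horospherical coordinates $(t,s)$,
\[
 -u\cdot u'=\cosh(t-t')+\tfrac12e^{t+t'}(s-s')^2\geq1 .
\]
For spins $u\in(\HH^2)^A$ on the terminals, define
\[
 \cE(u)=\sum_{\{i,j\}\subset A}\hW_{ij}(-u_i\cdot u_j-1),\qquad
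 Z_W(u)=\E e^{-\cE(u)} .
\]
Let $h_x=\sum_{i\in A}W_{xi}u_i$ for $x\in U$. Comparing densities gives
\begin{equation}\label{e:fields}
 e^{-\cE(u)}\,\nu^{W,W1_A}(dH)
 =K\exp\Bigl(\frac12\sum_{x,y\in U}G_{xy}\,h_x\cdot h_y\Bigr)\nu^{W,0}(dH),
\end{equation}
where $\log K=\sum_{i\in A,x\in U}W_{ix}
+\sum_{\{i,j\}\subset A}W_{ij}(u_i\cdot u_j+1)$.

\begin{lemma}\label{lem:mono}
$Z_W(u)$ is non-increasing in each weight. In particular,
$1-\E e^{-\ell\hW_{ab}}$ and $\tau_W(a,b)$ are non-decreasing in each weight.
\end{lemma}

\begin{proof}
As in \cite{Pou}, we reduce to two vertices. To vary the weight of an edge
$e$, condition on the block of $H$ indexed by $U\setminus e$. By (a) its law
does not depend on $W_e$, and the conditional expectation of $e^{-\cE(u)}$ is
the function $Z$ for the effective weights on $A\cup e$. So we may assume
that $U\subset e$. The case $U=\varnothing$ is clear.

Write $|h|=\sqrt{-h\cdot h}$. If $U=\{x\}$, then \eqref{e:fields} and the
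normalisation of \eqref{e:nu} give $Z_W(u)=Ke^{-|h_x|}$. The claim follows
from the reversed triangle inequality
$|h+\varepsilon u_i|\geq|h|+\varepsilon$. The same formula shows that the
effective weight of two edges in series, with weights $p$ and $q$, has
Laplace transform $e^{-f_\ell(p,q)}$, where
\[
 f_\ell(p,q)=\sqrt{p^2+q^2+2pq(1+\ell)}-p-q
\]
is non-decreasing in $p$ and $q$. With $m=p(1+\ell)$,
\[
 \partial_qf_\ell(p,q)=\Bigl(1-\frac{m^2-p^2}{(q+m)^2}\Bigr)^{-1/2}-1 .
\]
This is a series in $(q+m)^{-2}$ with non-negative coefficients, so it is
completely monotone in $q$. Hence $q\mapsto e^{-f_\ell(p,q)}$ is a mixture of
the functions $e^{-\ell'q}$, $\ell'\geq0$.

Finally let $U=e=\{x,y\}$. Put $p=|h_x|$, $q=|h_y|$ and
$-h_x\cdot h_y=pq(1+\ell)$, with $\ell\geq0$. By \eqref{e:fields}, up to a
factor independent of $W_e$, $Z_W(u)$ equals $\E e^{-\ell\hW}$ for three
edges in series with weights $p,W_e,q$. By (a) this is
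$\E e^{-f_\ell(p,\omega)}$, where $\omega$ is the effective weight of the
last two edges. It is therefore a mixture of the functions
$\E e^{-\ell'\omega}=e^{-f_{\ell'}(W_e,q)}$, which are non-increasing in
$W_e$. The last assertion follows from \eqref{e:two} and \eqref{e:kappa}.
\end{proof}

The next lemma says that boundary spins can only impede connections through
$U$.

\begin{lemma}\label{lem:dec}
Let $g\in A$, $x\in U$, and $\eta_y=W_{yg}$ for $y\in U$. Let $F$ be either
$(G\eta)_x^{1/2}$ or $\kappa((G\eta)_x/G_{xx})$. Then
\[
 \E[Fe^{-\cE(u)}]\leq Z_W(u)\,\tau_{U\cup\{g\}}(g,x).
\]
\end{lemma}

\begin{proof}
Edges between terminals contribute the same factor to both sides, so we
discard them. By \eqref{e:fields},
$e^{-\cE(u)}\nu^{W,W1_A}=K'\,T\,\nu^{W,\eta}$, where
\[
 T=\exp\Bigl(\frac12\sum_{(i,j)\in A^2\setminus\{(g,g)\}}
 (WGW)_{ij}\,u_i\cdot u_j\Bigr),\qquad
 \log K'=\sum_{i\in A\setminus\{g\},\,y\in U}W_{iy}.
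\]
Write $\E^\eta$ for expectation under $\nu^{W,\eta}$. Then
$\E^\eta T=Z_W(u)/K'$ is non-increasing in all weights, by
Lemma~\ref{lem:mono}. The ratio $(G\eta)_x/G_{xx}$ is the effective weight
between $x$ and $g$ in $U\cup\{g\}$. So, by (b) and \eqref{e:two},
$\E^\eta F=\tau_{U\cup\{g\}}(g,x)$ for both choices of $F$, and this is
non-decreasing in all weights.

It remains to show that $\E^\eta[FT]\leq\E^\eta F\,\E^\eta T$, which we do by
induction on $|U|$. If $U=\{x\}$, then $F$ is non-decreasing and $T$ is
non-increasing in $G_{xx}$, and Chebyshev's association inequality applies.
Otherwise choose $y\in U\setminus\{x\}$ and condition on $\omega=1/H_{yy}$.
By (a) and the Schur complement formula, we obtain the same problem on
$U\setminus\{y\}$ with the weights $W_{pq}+\omega W_{py}W_{yq}$, except that
$T$ is multiplied by $e^{-k\omega}$ for a constant $k\geq0$. Thus
$\E^\eta[F\mid\omega]$ is non-decreasing and $\E^\eta[T\mid\omega]$ is
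non-increasing in $\omega$. Apply the induction hypothesis given $\omega$,
and then Chebyshev's inequality in $\omega$.
\end{proof}

\section{Proof of Theorem~\ref{thm:SL}}\label{sec:SL}

For now the weights are deterministic. Given $t$, let $T$ be a spanning tree
chosen with probability proportional to $\prod_{e\in T}C_e$. For a
self-avoiding path $\gamma$ from $a$ to $b$, define its \emph{backbone
weight} by
\[
 \cB_W(\gamma)=\avg{e^{t_b/2}\,\P(\gamma\subset T\mid t)}_a,
 \qquad\text{so that}\qquad \tau_W(a,b)=\sum_\gamma\cB_W(\gamma).
\]
Take the vertices of $\gamma$ as the set $A$ of terminals, and let
$W^\gamma=\prod_{e\in\gamma}W_e$. By the matrix-tree theorem,
$D_W(t)=\det(e^tHe^t)D_{\hW}(t_A)$ and
\begin{equation}\label{e:pathprob}
 \P(\gamma\subset T\mid t)=W^\gamma I_\gamma,\qquad
 I_\gamma=\frac{\prod_{ij\in\gamma}e^{t_i+t_j}}{D_{\hW}(t_A)} .
\end{equation}

\begin{lemma}\label{lem:bb}
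Let $du=\prod_{i\in A\setminus\{a\}}e^{t_i}dt_i\,ds_i/2\pi$, with
$t_a=s_a=0$. For every function $F\geq0$ of $H$,
\[
 \avg{e^{t_b/2}I_\gamma F}_a=\int\E[Fe^{-\cE(u)}]\,e^{-t_b/2}\,du .
\]
In particular $\cB_W(\gamma)=W^\gamma\int Z_W(u)e^{-t_b/2}du$, and
$\cB_W(\gamma)/W^\gamma$ is non-increasing in every weight.
\end{lemma}

\begin{proof}
Condition on $H$. The product of $I_\gamma$ and the density of $t_A$ contains
$D_{\hW}$ to the power $-1/2$, and
\[
 D_{\hW}(t_A)^{-1/2}=\int
 e^{-\frac12\sum_{\{i,j\}}\hW_{ij}e^{t_i+t_j}(s_i-s_j)^2}
 \prod_{i\neq a}\frac{ds_i}{\sqrt{2\pi}} .
\]
The exponents add up to $-\cE(u)$, and
$\prod_{ij\in\gamma}e^{t_i+t_j}\prod_{i\neq a}e^{-t_i}
=e^{-t_b}\prod_{i\neq a}e^{t_i}$. Monotonicity follows from
Lemma~\ref{lem:mono}.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $\gamma$ be a self-avoiding path from $a$ to $y$, and let
$z,b\notin\gamma$. The total backbone weight of the paths from $a$ to $b$
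that begin with $\gamma$ and then the edge $yz$ is at most
\[
 \cB_W(\gamma)\,\kappa(W_{yz})\,\tau_{V\setminus\gamma}(z,b).
\]
\end{lemma}

\begin{proof}
Let $A$ be the vertex set of $\gamma$, and let $X=G_{bz}W_{zy}$. Condition on
$t$ and on $\gamma\subset T$. By Wilson's algorithm, the branch of $T$ from
$b$ joins $\gamma$ through $zy$ with the probability that the random walk
from $b$ in the network $C$ enters $A$ through $zy$. This probability is
$Xe^{t_y-t_b}$. Being at most one, it is bounded by its square root. So the
total weight in question is at most
\[
 \avg{e^{t_y/2}X^{1/2}\,\P(\gamma\subset T\mid t)}_a
 =W^\gamma\int\E[X^{1/2}e^{-\cE(u)}]\,e^{-t_y/2}\,du .
\]
Split $y$ into two terminals with the same spin, one of which carries only
the edge $yz$. This changes neither $\cE(u)$ nor the law of $H$. Apply
Lemma~\ref{lem:dec} with that terminal as $g$. As $z$ separates $g$ from the
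rest of $U$, we obtain $\E[X^{1/2}e^{-\cE(u)}]\leq
Z_W(u)\kappa(W_{yz})\tau_{V\setminus\gamma}(z,b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SL}]
The first inequality follows from Lemma~\ref{lem:mono}. For the second,
multiply the weight $\cB_{W'}$ of each path $(e_1,\dots,e_m)$ from $a$ to $b$
by
\begin{equation}\label{e:tele}
 1=\prod_{i\leq m}\frac{W_{e_i}}{W'_{e_i}}
 +\sum_{j\leq m}\frac{\Delta_{e_j}}{W'_{e_j}}
 \prod_{i<j}\frac{W_{e_i}}{W'_{e_i}} .
\end{equation}
By Lemma~\ref{lem:bb},
$\cB_{W'}(\gamma)W^\gamma/W'^\gamma\leq\cB_W(\gamma)$. So the first term
contributes at most $\tau_W(a,b)$. Group the other terms according to
$e_j=yz$ and the path $\gamma$ preceding it. By Lemmas~\ref{lem:bb}
and~\ref{lem:cut} they contribute at most
\[
 \sum_{y\neq z}\ \sum_{\gamma:a\to y}\cB_{W^{yz}}(\gamma)\,
 \frac{\Delta_{yz}}{W'_{yz}}\kappa(W'_{yz})\,
 \tau_{W'|_{V\setminus\gamma}}(z,b),
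\]
where $W^{yz}$ is $W$ with the weight of $yz$ set to zero.

Now average over the weights. The middle factor is independent of the other
two. Given the weights on $\gamma$, the first factor is non-increasing in the
remaining weights. The last factor is non-decreasing in them, and does not
depend on the weights on $\gamma$. By Harris's inequality the expectation of
the product is at most the product of the expectations. Lemma~\ref{lem:mono}
bounds the last expectation by $\tau'(z,b)$, and the sum of the first over
$\gamma$ by $\tau(a,y)$. This proves \eqref{e:SL}. For \eqref{e:SL2}, let $W$
consist of the weights inside $S$ and $\Delta$ of all the others.
\end{proof}

\section{Proof of Theorem~\ref{thm:range}}

Up to a logarithm, $\tau_W(x,y)$ is the mean of $(\hW_{xy}\wedge1)^{1/2}$,
while hitting probabilities are governed by $\hW_{xy}\wedge1$. We compare the
two after summation, using a positive definite kernel.

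\begin{lemma}\label{lem:cs}
For any weights on a finite set $V$ with $|V|\geq2$, let
\[
 \mathcal T=\sum_{x,y}\tau_W(x,y),\qquad
 \mathcal S=|V|+\sum_{x\neq y}\E(\hW_{xy}\wedge1).
\]
Then $\mathcal T\leq C(\log|V|)^4\mathcal S$, with $C$ absolute.
\end{lemma}

\begin{proof}
We may assume that the graph is connected. Define an infinite measure on
$\R^V$ by
\[
 \mathbf M(F)=\int_\R e^{-q}\avg{F(t+q)}_x\,dq .
\]
By \eqref{e:root} it does not depend on $x$. Let $r_{xy}=1/\cC(x,y)$ be the
effective resistance, with $r_{xx}=0$. The matrix $(e^{-r_{xy}})$ is positive
semi-definite, being the expectation of $e^{i\sqrt2(s_x-s_y)}$ for the
Gaussian free field $s$ of the network. With $f_k(t)=e^{t/2}1_{[k,k+1)}(t)$,
it follows that
\[
 Q(j,k)=\sum_{x,y}\mathbf M\bigl(f_j(t_x)f_k(t_y)e^{-r_{xy}}\bigr)
\]
satisfies $Q(0,k)^2\leq Q(0,0)Q(k,k)$.

A term with $x=y$ equals $1_{j=k}$. A term with $x\neq y$ equals
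\[
 \E\int_j^{j+1}\!\!\int_k^{k+1}p_w(t'-t)\,
 \exp\bigl(-e^{-t-t'}/w\bigr)\,dt'\,dt,\qquad w=\hW_{xy}.
\]
For $j=k$ the double integral is at most $\kappa(w)$, so
$Q(k,k)\leq\mathcal T$. For $j=k=0$ it is at most
$\exp(-e^{-2}/w)\leq C(w\wedge1)$, so $Q(0,0)\leq C\mathcal S$. For $j=0$,
$k\geq1$ and $e^{-k}\leq w<e^{1-k}$, the integrand is at least $c\sqrt w$,
which is at least $c\kappa(w)/k$. Therefore
\[
 \sum_{x\neq y}\E\bigl[\kappa(\hW_{xy});\,e^{-k}\leq\hW_{xy}<e^{1-k}\bigr]
 \leq Ck\sqrt{\mathcal S\mathcal T}.
\]
Sum over $1\leq k\leq m=\lceil3\log|V|\rceil$. The values $\hW_{xy}<e^{-m}$
contribute at most $C|V|^2me^{-m/2}\leq C|V|$ to $\mathcal T$. The diagonal
and the values $\hW_{xy}\geq1$ contribute at most $\mathcal S$. Thus
$\mathcal T\leq C\mathcal S+Cm^2\sqrt{\mathcal S\mathcal T}$, which gives the
claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
Apply Lemma~\ref{lem:cs} to $V=\Lambda_{2r}$ and average over the weights. By
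Lemma~\ref{lem:mono} and translation invariance,
$\E\mathcal T\geq|\Lambda_r|\chi_r$. For the same reasons, and by
\eqref{e:hit} and \eqref{e:two},
\[
 \E\mathcal S\leq C|\Lambda_{2r}|\Bigl(1+
 \sum_{y\in\Lambda_{4r}\setminus\{0\}}\E[\cC(0,y)\wedge1]\Bigr),
\]
where the right-hand side may be computed in any box containing
$\Lambda_{4r}$.

Let $C_0=\sum_yC_{0y}$. Given the environment, the first excursion visits $y$
with probability $\cC(0,y)/C_0$. So for $k\geq1$ the last sum is at most
\[
 k\,\E[R\wedge|\Lambda_{4r}|]+|\Lambda_{4r}|\,\P(C_0>k).
\]
By \eqref{e:hit}, $\avg{e^{-(\ell+\ell^2/2)C_0}}_0=e^{-\ell\sum_yW_{0y}}$.
Continuing this Laplace transform to $\ell=-\frac12$ gives
$\E e^{3C_0/8}=\E e^{\sum_yW_{0y}/2}\leq C$. Take $k$ to be a large multiple
of $\log r$, and let the box increase to $\Z^d$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lr}}

Throughout this section we consider the long-range ERRW with
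$\alpha\leq1/40$. The \emph{model with cutoff $N$} is the one with kernel
$J(x)1_{|x|\leq N}$, where $1\leq N\leq\infty$.

A walk that is killed after visiting relatively few vertices cannot detect
cycles through long edges, so it behaves as on a tree of copies of the model
with cutoff. On this tree the environment is a branching random walk, which
for $\beta<\beta_c$ cannot be too supercritical. This bounds the probability
of being killed, uniformly as $\beta\uparrow\beta_c$. A second application of
the backbone expansion carries the bound past $\beta_c$.

\subsection{Killing}

Given a \emph{killing exponent} $k$, we kill the VRJP when $\sum_yk(L^y)$
exceeds an independent standard exponential variable. We use the exponents
\[
 \rho(1-e^{-\ell})\quad\text{and}\quad\rho\sqrt\ell .
\]
In both cases $e^{-k(\ell)}=\E e^{-\ell\zeta}$, with $\zeta$ a Poisson or a
$\frac12$-stable variable. So killing is the same as jumping to a ghost
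vertex $g$ attached with i.i.d.\ weights $W_{yg}=\zeta_y$. We may equally
well attach a separate ghost leaf to each vertex.

Let $m_N(\rho)$ be the probability of being killed before $L^0=1$, with the
first exponent and cutoff $N$. Let $M(\beta,\rho)$ be the probability of
being killed before $L^0$ reaches an independent level with law $\pi$, with
the second exponent and no cutoff. By \eqref{e:two} and \eqref{e:kappa}, the
analogue of $M$ on a torus is $\E\tau_W(0,g)$. The function $m_N(\rho)$ is
concave and non-decreasing in $\rho$, and non-decreasing in $N$ by
Lemma~\ref{lem:mono}. By \eqref{e:two}, the probability of being killed
before $L^0=\ell$ is concave in $\ell$.

We use the following description of the walk \cite{ST}. Measure the time spent
at $y$ by $T^y=\log(1+L^y)$. An edge $e=xy$ is then crossed at rate
$W_ee^{T^x+T^y}$. Given the past, $W_e$ is a Gamma variable with shape
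$a_e+N_e$ and rate $e^{T^x+T^y}$. So, after averaging over $W$, the edge is
crossed at rate $a_e+N_e$, and given the jump chain the holding times are
independent. A first visit has a holding time of rate at most $1+\beta$. For
$\rho\leq1$ it therefore kills the walk with probability at least
$c\rho/(1+\beta)$, with either exponent. In particular killing probabilities
are limits of their finite-volume versions. Considering only the first
excursion gives, for $\beta$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{e:mR}
 m_N(\rho)\geq c\rho\,\E[R\wedge\rho^{-1}],\qquad
 M(\beta,\rho)\geq c\,\P(R\geq\rho^{-1}),
\end{equation}
where $R$ refers to the same model as the left-hand side.

Conversely,
\begin{equation}\label{e:conv}
 \theta(\beta)=0\quad\Longrightarrow\quad
 \lim_{\rho\downarrow0}m_\infty(\rho)=0 .
\end{equation}
Indeed, on a finite graph the excursions from $0$ are identically
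distributed, and the mean number started before $L^0=1$ is
$\frac32\E C_0\leq\frac32\beta$. So more than $jn$ vertices are visited by
then with probability at most $j\P(R>n)+3\beta/(2j)$. This bound passes to
$\Z^d$, and shows that finitely many vertices are visited if $\theta=0$.

\subsection{Unfolding the long edges}

Let $N$ be large, let $N'\in\{N^2,\infty\}$, and put
$\mu=\beta\sum_{N<|x|\leq N'}J(x)\asymp\beta N^{-\alpha}$. A \emph{block} is
a copy of $\Z^d$ with the random weights of the model with cutoff $N$. The
\emph{unfolded graph} is built recursively from a root block. To each vertex
we attach \emph{long edges}, whose weights form a Poisson process of
intensity $\mu e^{-w}dw/w$. Each long edge leads to the origin of a new
independent block. Killing probabilities on the unfolded graph are limits of
those on finite graphs, obtained by replacing the blocks by large tori and
keeping finitely many long edges.

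\begin{lemma}\label{lem:unfold}
For either exponent, $\rho\leq1$ and any $\ell$, the probabilities of being
killed before $L^0=\ell$ on the unfolded graph and in the model with cutoff
$N'$ differ by at most $C(1+\beta)^2\rho^{-2}N^{-d}$.
\end{lemma}

\begin{proof}
Use the time scale $T$ and average over the weights. The uncrossed long edges
at $y$ have conditional intensity $\mu\exp(-we^{T^y})dw/w$, so new long edges
are crossed at total rate $\mu$. A long edge that has been crossed $N_e$
times is crossed at rate $N_e$.

Give the long edges independent displacements, with law $\beta J(x)/\mu$ on
$N<|x|\leq N'$. These define a projection to $\Z^d$ that is a translation on
each block. The projected walk has the jump rates of the model with cutoff
$N'$ until two visited vertices have the same image. For two given vertices
this has probability at most $\max_{|x|>N}\beta J(x)/\mu\leq CN^{-d}$. The
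walk on the unfolded graph is independent of the displacements, and the
number of vertices that it visits before being killed has second moment at
most $C(1+\beta)^2\rho^{-2}$.
\end{proof}

\begin{proposition}\label{prop:crit}
There are constants $N_0$ and $C_1$, depending only on $d$ and $J$, such that
$\theta(\beta)>0$ whenever $N\geq N_0$,
$N^{-d/16}\leq\beta\leq N^{d/16}$ and, for some $\rho>0$,
\begin{equation}\label{e:crit}
 m_N(\rho)\geq\max\{N^{-d/8},\,C_1\rho N^\alpha/\beta\}.
\end{equation}
\end{proposition}

\begin{proof}
Take $N'=N^2$ and $\rho'=N^{-d/4}$. Let $m>0$ be the probability of being
killed before $L^0=1$ on the unfolded graph, with exponent
$\rho'(1-e^{-\ell})$.

Observed on the different sides of a cut vertex, the VRJP gives independent
VRJPs. Hence the walk observed in the root block is killed with exponent
\[
 k(\ell)=\rho'(1-e^{-\ell})+\mu\int q_w(\ell)\,e^{-w}\frac{dw}w .
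\]
Here $q_w(\ell)$ is the probability of being killed beyond a long edge of
weight $w$ before the local time at its base reaches $\ell$. For
$w\in[1,2]$, with probability at least $c$ the local time at the far end of
the edge reaches $1$ before that at its base does. So $q_w(1)\geq cm$, and by
concavity $k(\ell)\geq c_0\mu m(1-e^{-\ell})$ with $c_0$ absolute. Thus
$m\geq m_N(c_0\mu m)$.

Choose $C_1$ such that \eqref{e:crit} implies $c_0\mu m_N(\rho)\geq2\rho$. If
$c_0\mu m<\rho$, concavity of $m_N$ would give $m\geq2m$. Therefore
$m\geq m_N(\rho)$, and Lemma~\ref{lem:unfold} gives
\[
 m_{N^2}(\rho')\geq m_N(\rho)-N^{-d/4}\geq\tfrac12N^{-d/8}.
\]
Since $2\alpha<d/16$, the pair $(N^2,\rho')$ again satisfies the hypotheses.
On iterating, the errors add up to at most $\frac12N^{-d/8}$. So
$m_\infty\geq\frac12N^{-d/8}$ along a sequence of values of $\rho$ tending to
zero, and \eqref{e:conv} completes the proof.
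\end{proof}

Killing at the origin alone gives $m_N(1)\geq c$. Taking $\rho=1$ and
$N=\lceil\beta^{16/d}\rceil$ with $\beta$ large shows that $\beta_c<\infty$.
By Corollary~\ref{cor:chi}, $\beta_c>0$.

\begin{lemma}\label{lem:apriori}
For $\beta_c/2\leq\beta<\beta_c$ and $N$ large, uniformly in $\beta$, the
model with cutoff $N$ on any sufficiently large torus $V$ satisfies
$\sum_y\tau_V(0,y)\leq N^{17\alpha}$.
\end{lemma}

\begin{proof}
Let $r=N^2$, $N_1=(8r+1)^8$ and $\rho=N_1^{-d/8}=1/|\Lambda_{4r}|$. Since
\eqref{e:crit} fails, $m_{N_1}(\rho)\leq C\rho N_1^\alpha$. Apply
\eqref{e:mR} and Theorem~\ref{thm:range} to the model with cutoff $N_1$. This
gives $\chi_r\leq Cr^{8\alpha}(\log r)^5\leq\frac12N^{17\alpha}$. By
monotonicity the same bound holds with cutoff $N$. For that model, at most
$N$ values of $k$ contribute to the inner sum in \eqref{e:avg}. So some
$k\leq r$ has $\varphi_k\leq CN\chi_r/r\leq\frac12$, and \eqref{e:phi}
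applies.
\end{proof}

\subsection{A bound below the critical point}

The next proof uses a branching random walk killed outside an interval. The
cosine test function and the second moment method are standard in that
setting \cite{Ke,GHS}.

\begin{proposition}\label{prop:M}
There is an absolute constant $C_2$ such that
$M(\beta,\rho)\leq C\rho^{1-C_2\alpha/d}$ for all
$\beta_c/2\leq\beta<\beta_c$ and $\rho\leq1$.
\end{proposition}

\begin{proof}
We may assume that $\rho$ is small. Put
\[
 n=\rho^{-8},\qquad\lambda=\log n,\qquad N=\lceil n^{300/d}\rceil,\qquad
 \bar\chi=N^{17\alpha}.
\]
Consider the unfolded graph with separate ghost leaves, and with blocks
replaced by large tori. All estimates will be uniform in the size of the
torus. The increments of the field in different blocks, along long edges and
along ghost edges are independent. Within a block we write $t$ for the field
relative to its origin. At each vertex, the weights $w$ and increments $v$ of
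the long edges form a Poisson process of intensity
$\mu e^{-v/2}p_w(v)e^{-w}w^{-1}dw\,dv$.

\smallskip\noindent\emph{Step 1: a truncated branching random walk.}
For $y$ in a block let $X_y=\sum_ze^{(t_z-t_y)/2}$, the sum being over the
block. By Lemma~\ref{lem:apriori}, $\E X_0\leq\bar\chi$. Call $y$ \emph{good}
if $X_0\leq n$, $X_y\leq n$, and either $y=0$ or $\hW_{0y}\geq1/n$, where
$\hW$ refers to the block. There are at most $n$ good vertices, and they
satisfy $|t_y|\leq2\lambda$. Call a long edge \emph{good} if $w\geq1/n$ and
$|v|\leq\lambda$. The \emph{children} of a block are the blocks attached to
it by good edges at good vertices. The displacement of a child is $t_y+v$.
Define $\Phi>0$ and a random variable $S$ by
\[
 \E\sum_{\text{children}}e^{(t_y+v)/2}F(t_y+v)=\Phi\,\E F(S).
\]
Then $|S|\leq3\lambda$, and $S$ is a sum of two independent terms,
corresponding to $t_y$ and $v$. The second is symmetric because $p_w$ is
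even, and its variance is bounded below. The first is symmetric by
\eqref{e:root} and the automorphism $z\mapsto y-z$ of the torus, since
goodness depends only on the weights and the increments of $t$, and is
symmetric in $0$ and $y$. Thus $S$ is symmetric and
$c\leq\sigma^2=\E S^2\leq9\lambda^2$.

\smallskip\noindent\emph{Step 2: for $N'=\infty$ and all large tori,}
\begin{equation}\label{e:Phi}
 \Phi\leq1+\frac{\sigma^2}{32\lambda^2}.
\end{equation}
Suppose that this fails for arbitrarily large tori. Passing to $N'=N^2$
multiplies $\Phi$ by $1-O(N^{-\alpha})$ and preserves the law of $S$, so that
then $\Phi\geq1+\sigma^2/(40\lambda^2)$. Let
\[
 f(a)=e^{a/2}\cos(a/10\lambda)\,1_{|a|<5\pi\lambda}\leq n^8 .
\]
The cosine is non-positive for
$5\pi\lambda\leq|a|\leq(5\pi+3)\lambda$. By symmetry of $S$,
\[
 \E\sum_{\text{children}}f(a+t_y+v)\geq\Phi f(a)\,\E\cos(S/10\lambda)
 \geq(1+\delta)f(a),\qquad\delta=\frac{\sigma^2}{60\lambda^2}.
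\]

Start a branching random walk with one particle at $0$. Discard particles
where $f=0$, and discard all the children of a particle at $a$ with the
probability that makes the mean of this sum exactly $(1+\delta)f(a)$. Given
its block, the children of a particle form a Poisson process of total mass at
most $Cn\lambda$. So the second moment of the sum is at most
$n^{11}(1+\delta)f(a)$. It follows that
\[
 Y_j=(1+\delta)^{-j}\sum_{\text{generation }j}f(a)
\]
is a martingale with $\E Y_j=1$ and $\E Y_j^2\leq1+n^{11}/\delta\leq n^{12}$.
Take $j=\lceil\lambda^4\rceil$. By the Paley--Zygmund inequality, with
probability at least $n^{-12}/4$ generation $j$ has at least
$(1+\delta)^j/(2n^8)$ particles, which exceeds any fixed power of $n$.

Now use the exponent $\rho'(1-e^{-\ell})$ with $\rho'=n^{-104}$. Positions of
particles satisfy $e^{-2a}\leq n^{32}$. So, independently with probability at
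least $c\rho'$, the ghost edge at the origin of each particle has resistance
at most $n^{32}$. The resistance between the origins of a particle at $a$ and
of one of its children is at most
\[
 e^{-2a}\Bigl(\frac{e^{-t_y}}{\hW_{0y}}+\frac{e^{-2t_y-v}}w\Bigr)\leq2n^{38},
\]
the first term being absent if $y=0$. Hence, with probability at least
$n^{-12}/8$, the conductance from the root to the ghost leaves is at least
$n^{-39}$. By \eqref{e:hit} and Lemma~\ref{lem:unfold},
\[
 m_{N^2}(\rho')\geq cn^{-51}-Cn^{208-300}\geq n^{-52}.
\]
As $(N^2)^{-d/8}\leq n^{-75}$ and $\rho'N^{2\alpha}\leq Cn^{-89}$, condition
\eqref{e:crit} holds for $(N^2,\rho')$. This contradicts $\beta<\beta_c$.

\smallskip\noindent\emph{Step 3: a linear inequality.}
Take $N'=\infty$ and the exponent $\rho\sqrt\ell$. Let $\cC$ be the
conductance from the root to the ghost leaves, defined as an increasing limit
over finite subgraphs, and let
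\[
 \Psi(a)=e^{-a/2}\,\E[1\wedge e^{2a}\cC].
\]
We claim that, with $\varepsilon=C\bar\chi\rho$,
\begin{equation}\label{e:lin}
 \Psi(a)\leq\Phi\,\E\Psi(a+S)+\varepsilon\quad(a\in\R),\qquad
 \Psi(a)\leq\varepsilon\quad(|a|>\lambda).
\end{equation}

Write the conductance of the ghost edge at $y$ as $e^{2t_y}c_y$. By
\eqref{e:hit}, $\E e^{-(\ell+\ell^2/2)c_y}=e^{-\rho\sqrt\ell}$, and hence
\begin{equation}\label{e:leaf}
 \E[1\wedge e^{2a}c_y]\leq C\rho e^{a/2}.
\end{equation}
We have $\cC\leq c_0+C_0$, where the total conductance $C_0$ of the other
edges at the root has mean at most $\beta$. So
$\Psi(a)\leq\min\{e^{-a/2},C\rho+\beta e^{3a/2}\}$. This shows that $\Psi$ is
bounded, and gives the second part of \eqref{e:lin}. Using
$1\wedge x\leq x^{1/4}$ and H\"older's inequality, the event $X_0>\sqrt n$
contributes at most $C\rho+\beta^{1/4}(\bar\chi/\sqrt n)^{3/4}$ to $\Psi(a)$.

Suppose that $X_0\leq\sqrt n$. Then $0$ is good, and a bad vertex has
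$\hW_{0y}<1/n$ or $t_y<-\lambda$. Ground the bad vertices of the root block
and the far ends of its bad edges. Dirichlet's principle, applied with the
equilibrium potential between $0$ and the bad vertices, gives
\begin{equation}\label{e:split}
 \cC\leq\sum_{\text{children}}e^{2(t_y+v)}\cC'
 +\sum_ye^{2t_y}c_y
 +\sum_ye^{2t_y}\sum_{\text{bad edges at }y}we^v
 +\sum_{y\text{ bad}}\hW_{0y}e^{t_y},
\end{equation}
where the $\cC'$ are independent copies of $\cC$. As $x\mapsto1\wedge x$ is
subadditive, we can treat the terms separately. The first sum contributes at
most $\Phi\E\Psi(a+S)$ to $\Psi(a)$, and the second at most $C\rho\bar\chi$,
by \eqref{e:leaf}.

If $v$ has density $e^{-v/2}p_w(v)$, then $\E e^v=1$ and
$\E[e^v;|v|>\lambda]=\P(|v|>\lambda)\leq e^{-wn/4}$. Therefore
\[
 \E\bigl[we^v;\ w<1/n\text{ or }|v|>\lambda\bigr]\leq Cwe^{-wn/4}
 \leq Cn^{-1/2}\kappa(w).
\]
So each inner sum in the third term of \eqref{e:split} has mean at most
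$Cn^{-1/2}$, and the fourth term has mean at most $Cn^{-1/2}\bar\chi$ on our
event. By $1\wedge x\leq x^{1/4}$ and Jensen's inequality, these two terms
contribute at most $C\bar\chi n^{-1/8}=C\bar\chi\rho$. This proves
\eqref{e:lin}.

\smallskip\noindent\emph{Step 4: conclusion.}
Run a random walk with steps distributed as $S$ from a point of
$[-\lambda,\lambda]$ until it leaves this interval. It stops in
$[-4\lambda,4\lambda]$, so its expected duration is at most
$D=16\lambda^2/\sigma^2$. By \eqref{e:lin} and optional stopping,
\[
 \|\Psi\|_\infty\leq\varepsilon
 +D\bigl(\varepsilon+(\Phi-1)_+\|\Psi\|_\infty\bigr).
\]
By \eqref{e:Phi}, $D(\Phi-1)\leq\frac12$, and so
$\|\Psi\|_\infty\leq C\lambda^2\bar\chi\rho$. By \eqref{e:hit}, the
probability of being killed before $L^0=\ell$ is at most
$1\wedge C\lambda^2\bar\chi\rho\sqrt{1+\ell}$. Integrate against $\pi$, using
the tail bound after \eqref{e:kappa}, and apply Lemma~\ref{lem:unfold}. This
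gives $M(\beta,\rho)\leq C\lambda^4\bar\chi\rho$. Since
$\bar\chi\leq C\rho^{-40800\alpha/d}$, we may take $C_2=5\cdot10^4$.
\end{proof}

\subsection{Crossing the critical point}

The last ingredient is an integrated analogue of a differential inequality of
Aizenman and Barsky \cite{AB}.

\begin{proposition}\label{prop:AB}
Let $M=M(\beta,\rho)$ and $M'=M(\beta+\varepsilon,\rho)$, where
$\beta,\varepsilon,\rho>0$. Then, with $C_3$ absolute,
\[
 M'\leq M+C_3\frac\varepsilon\rho MM' .
\]
\end{proposition}

\begin{proof}
It suffices to work on a torus with a single ghost $g$ and stable weights
$\zeta$. Write $W'=W+\Delta$, with
$\Delta_{yz}\sim\mathrm{Gamma}(\varepsilon J(z-y),1)$ and $\Delta_{yg}=0$.
Expand $\tau_{W'}(0,g)$ using \eqref{e:tele}. The first term contributes at
most $M$ to $M'$.

Consider the terms with a given initial path $\gamma$ from $0$ to $y$ and a
given edge $e_j=yz$. Let $\gamma g$ be $\gamma$ followed by the edge $yg$,
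and take its vertices as the terminals $A$. The sum over self-avoiding
continuations from $z$ to $g$ is evaluated by the matrix-tree theorem and the
identity $G_{zx}=\sum_{\gamma':z\to x}W'^{\gamma'}
\det H_{U\setminus\gamma'}/\det H$. As in \eqref{e:pathprob}, we find that
the path from $0$ to $g$ in $T$ begins with $\gamma$ and $yz$ with
conditional probability
\[
 W'^\gamma W'_{yz}\,\psi\,I_{\gamma g},\qquad\psi=(G\zeta)_z .
\]
By Lemma~\ref{lem:bb}, these terms contribute
\begin{equation}\label{e:AB1}
 \int\E\bigl[W^\gamma\Delta_{yz}\,\psi\,e^{-\cE(u)}\bigr]e^{-t_g/2}\,du,
\end{equation}
where $H$ and $\cE$ refer to $W'$, and $\E$ also averages over the weights.

For a Gamma variable, $\E[\Delta_{yz}F(\Delta_{yz})]=\varepsilon J(z-y)
\int_0^\infty e^{-w}\,\E F(\Delta_{yz}+w)\,dw$. Let $q=-u_y\cdot u_g\geq1$.
Increasing $W'_{yz}$ by $w$ multiplies $K$ in \eqref{e:fields} by $e^w$ and
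adds $wu_y$ to $h_z$. So it multiplies the density in \eqref{e:fields} by at
most $\exp(w-\frac12w^2G_{zz}-wq\psi)$. With $\omega=\psi/G_{zz}$,
\[
 \psi\int_0^\infty e^{-\frac12w^2G_{zz}-wq\psi}\,dw
 \leq\min\bigl\{q^{-1},2\sqrt{\psi\omega}\bigr\}
 \leq Cq^{-1/2}\bigl(\sqrt\psi+\kappa(\omega)\bigr).
\]
Apply Lemma~\ref{lem:dec} to both terms, then Harris's inequality as in
Section~\ref{sec:SL}, and then Lemma~\ref{lem:mono}. Since
$\sum_zJ(z-y)\leq1$, the sum of \eqref{e:AB1} over $z$ is at most
\begin{equation}\label{e:AB2}
 C\varepsilon M'\int\E\bigl[W^\gamma Z_W(u)\bigr]\,q^{-1/2}e^{-t_g/2}\,du .
\end{equation}

On the other hand,
\[
 M=\sum_\gamma\E\cB_W(\gamma g)
 =\sum_\gamma\int\E\bigl[W^\gamma\zeta_yZ_W(u)\bigr]e^{-t_g/2}\,du .
\]
The function $Z_W(u)$ depends on $\zeta_y$ only through the factor
$e^{-\zeta_y(q-1)}$, and
\[
 \E\bigl[\zeta_ye^{-\zeta_y(q-1)}\bigr]
 =\frac\rho{2\sqrt{q-1}}\,\E e^{-\zeta_y(q-1)}
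 \geq\frac\rho{2\sqrt q}\,\E e^{-\zeta_y(q-1)}.
\]
Hence the sum of \eqref{e:AB2} over $\gamma$ is at most
$C\varepsilon M'M/\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lr}]
Let $C_*=4C_2$ and $p=C_2\alpha/d\leq\frac14$. We have seen that
$0<\beta_c<\infty$, and the lower bound in \eqref{e:lr1} follows from
Corollary~\ref{cor:chi} and Theorem~\ref{thm:range}.

Let $\beta_c\leq\beta'\leq\beta_c+c\rho^p$ with $c$ small, and choose
$\beta<\beta_c$ close enough to $\beta_c$. By Proposition~\ref{prop:M},
$C_3(\beta'-\beta)M(\beta,\rho)/\rho\leq\frac12$. Proposition~\ref{prop:AB}
and \eqref{e:mR} then give
\[
 \P_{\beta'}(R\geq\rho^{-1})\leq CM(\beta',\rho)\leq C\rho^{1-p}.
\]
Taking $\beta'=\beta_c$ and summing over $\rho^{-1}=1,\dots,n$ gives the
upper bound in \eqref{e:lr1}. Taking $c\rho^p=\beta'-\beta_c$ gives
$\theta(\beta')\leq C(\beta'-\beta_c)^{(1-p)/p}$ for $\beta'$ near
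$\beta_c$, which implies \eqref{e:lr2}.
\end{proof}

\appendix
\section{The Bethe lattice}\label{app:tree}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
On a tree, the pairs $(W_e,v_e)$ of weights and increments of $t$ are i.i.d.
The walk is transient if $b\,\E e^{v/2}>1$; see \cite{BS} for the VRJP and,
in an equivalent form, \cite{Pe} for the ERRW. So $b\,\E e^{v/2}\leq1$ at
$\beta_c$.

Number the edges of the path to a vertex at depth $n+1$ by $0,\dots,n$, and
let $S_k=v_1+\dots+v_k$. Given the environment, the first excursion visits
this vertex with probability at most
\[
 1\wedge\frac{e^{v_0}}{W_0}\min_{1\leq k\leq n}W_ke^{S_{k-1}+S_k},
\]
and we use $1\wedge x\leq x^{3/8}$. Given $W_0=w$, the variable
$e^{v_0}/W_0$ has Laplace transform
$\exp(w-\sqrt{w^2+2s})\geq e^{-\sqrt{2s}}$, so its moment of order $3/8$ is
finite.

Tilt the law of each of the other edges by $e^{v/2}$, and write
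$\widetilde\E$ for the new expectation. The walk $S$ becomes symmetric. Let
$j\in[0,n]$ be the time of its minimum and choose $k=j\vee1$, so that
$S_{k-1}+S_k=2S_j+|v_k|$. Then
\[
 \E R\leq C+C\sum_{n\geq1}\widetilde\E\Bigl[(W_ke^{|v_k|})^{3/8}\,
 e^{S_j/4}\,e^{-(S_n-S_j)/2}\Bigr].
\]
Split the walk at time $j$ and reverse its first part. Both parts then stay
non-negative, and the sum is at most
$C\,\Gamma^2\,\widetilde\E(We^{|v|})^{3/8}$, where
\[
 \Gamma=\sup_{x\geq0}\sum_{i\geq0}\widetilde\E\Bigl[e^{-(x+S_i)/4};\
 \min_{l\leq i}(x+S_l)\geq0\Bigr].
\]
Splitting again at the minimum, the duality lemma \cite[Section~XII.2]{Fe}
expresses this sum through the renewal measures of the ladder heights. These
give bounded mass to unit intervals, so $\Gamma<\infty$. Finally,
$We^{|v|}\leq2W+2W(\cosh v-1)$, so $\widetilde\E(We^{|v|})^{3/8}<\infty$ by
the Cauchy--Schwarz inequality and $\E e^v=1$.
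\end{proof}

\end{document}
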